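\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fn}{\mathfrak{n}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}

\title{Global rigidity of commuting polarized endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for commuting polarized endomorphisms
whose degrees are multiplicatively dependent. It covers in particular
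the remaining case of the Fatou--Julia--Ritt problem on $\PP^k$,
$k\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety and $L$ an ample line
bundle. A morphism $f:X\to X$ is \emph{polarized}, of degree $q\geq2$,
if $f^*L\cong L^q$. The basic examples are the endomorphisms of
$\PP^k$ of algebraic degree $q$. Two commuting polarized maps $f,g$
define an action of $\N^2$ on $X$. We say that this action has a
\emph{rank one factor} if $u\circ f^m=u\circ g^n$ for some nonconstant
rational function $u$ and some $m,n\geq1$. We call it \emph{toral} if,
up to iteration and a finite quotient, it is an action by bundle maps
on a principal $(\C^*)^s$-bundle over a compact complex torus; see
section~\ref{defs}. Latt\`es, monomial and Chebyshev maps give toral
actions.

\begin{theorem}\label{proj}
Let $f,g$ be commuting endomorphisms of $\PP^k$ of degrees
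$d_f,d_g\geq2$, with $d_f^i=d_g^j$ for some $i,j\geq1$. If the action
has no rank one factor, then it is toral and both maps are critically
finite.
\end{theorem}

Rank one factors do occur, and the main theorem allows them. It says
that suitable iterates of $f$ and $g$ agree on the base of a fibration,
that they are orbifold coverings along its general fibers, and that
they are toral on a Zariski dense family of periodic fibers.

Commuting rational functions of one variable were studied by Fatou
\cite{fa}, Julia \cite{ju} and Ritt \cite{ri}. Either they share an
iterate or they are monomial, Chebyshev or Latt\`es maps. Eremenko
\cite{er} gave a dynamical proof by way of orbifolds. On $\PP^k$, Dinh
and Sibony \cite{ds} treated the case in which $d_f^i\neq d_g^j$ for
all $i,j\geq1$. They showed that such a pair is induced by affine maps
of $\C^k$ through a quotient by a discrete group. The case of dependent
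degrees was done by Dinh \cite{di} for polynomial maps of $\C^2$ that
extend to $\PP^2$, and by Kaufmann \cite{ka} for all endomorphisms of
$\PP^2$. As far as we know it has remained open for $k\geq3$. In these
dimensions a commuting pair with no common iterate need not be
critically finite, so the answer has to take a different form.

The form is suggested by the rigidity theory of higher rank abelian
actions, where absence of rank one factors forces an action to be
algebraic \cite{rh,rw,sy}. Our method has parallels with that of Rodriguez Hertz
\cite{rh}. He studies a conjugacy at a periodic orbit, where the action
can be linearized. Elements close to the wall of a Weyl chamber make
the conjugacy split, and the exponents of the two actions come out
proportional. A homoclinic orbit then brings regularity from an
ordinary point to the periodic one. In our setting ramification indices
take the place of H\"older exponents, and periodic divisors that of
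periodic points. Moving along walls shows that the exponent of
ramification is proportional to the exponent of the degree, and then
that it vanishes, apart from totally invariant divisors and divisors
coming from a rank one factor. A path along the wall, from a
postcritical divisor to an ordinary one, replaces the homoclinic orbit.

We do not give a list of normal forms, as \cite{ka} does on $\PP^2$,
and we do not study how the toral fibers vary. We also leave the
following open.

\begin{problem}
Does theorem~\ref{main} hold on every normal projective variety when
the degrees are multiplicatively independent, with the base reduced to
a point?
\end{problem}

Section~\ref{defs} contains the definitions and the main theorem.
Sections~\ref{wall} and~\ref{ram} are algebraic and construct the
orbifold. Section~\ref{lin}, which does not depend on them, uniformizes
polarized orbifold coverings. The short section~\ref{end} combines the
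two parts.

\section{Definitions and statements}\label{defs}

\subsection{Definitions}

\subsubsection{Orbifolds}
Let $h:X\to X'$ be a finite surjective morphism of normal varieties.
For a prime divisor $D$ of $X$, write $hD$ for its image and $e_h(D)$
for the coefficient of $D$ in $h^*(hD)$. These indices multiply under
composition. The divisor $D$ is \emph{critical} if $e_h(D)>1$. There
are finitely many critical divisors.

A \emph{weight} on $X$ is a function $\nu$ from prime divisors to
$\{1,2,\dots,\infty\}$ that equals $1$ outside a finite set. Put
$\Delta_\nu=\sum(1-1/\nu(D))D$. The map $h$ is an \emph{orbifold
covering} from $(X,\nu)$ to $(X',\nu')$ if
$$
\nu'(hD)=e_h(D)\,\nu(D)
$$
for all $D$. This is the same as saying that the ramification divisor
of $h$ is $h^*\Delta_{\nu'}-\Delta_\nu$.

\subsubsection{Toral pairs}
Let $Y$ be a principal $(\C^*)^s$-bundle over a compact complex torus
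$A$. We allow $s=0$ and $\dim A=0$. A \emph{bundle map} is a
holomorphic map $Y\to Y$ that covers an affine map of $A$ and is
equivariant with respect to an isogeny of $(\C^*)^s$. A commuting pair
$f,g$ on a normal projective variety $V$ is \emph{toral} if there are
such a $Y$, a finite group $F$ of invertible bundle maps, and an open
embedding $Y/F\to V$ whose image contains a dense Zariski open set,
such that some iterates of $f$ and $g$ lift to commuting bundle maps.

\subsubsection{The wall and the rank one factor}
If the degrees of $f$ and $g$ are dependent, we may pass to iterates
and assume that they are equal. For $a=(a_1,a_2)\in\N^2$, with
$0\in\N$, put $f_a=f^{a_1}g^{a_2}$ and $e_a=e_{f_a}$. The degree of
$f_a$ is $q^{\chi(a)}$, where $\chi(a)=a_1+a_2$. The \emph{wall} is the
line $\ker\chi\subset\R^2$. It is spanned by $c=(-1,1)$. Let
$$
\F=\{u\in\C(X):\ u\circ f^n=u\circ g^n\text{ for some }n\geq1\}.
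$$
If this identity holds for $n$ then it holds for the multiples of $n$.
So $\F$ is a field, and it is stable under $f^*$ and $g^*$. A prime
divisor is \emph{horizontal} if its valuation is trivial on $\F$. Since
$\F$ is finite over $f^*\F$, a divisor $D$ is horizontal if and only if
$fD$ is, and likewise for $g$.

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $f,g$ be commuting endomorphisms of a normal projective variety
$X$, with $f^*L\cong g^*L\cong L^q$ for an ample $L$ and some $q\geq2$.
Replace $f,g$ by $f^m,g^m$ for a suitable $m\geq1$. Then either $f=g$,
or $f$ and $g$ lift to finite morphisms of a normal projective
birational model $\hat X\to X$ that carries a fibration
$\pi:\hat X\to B$ with the following properties.
\begin{enumerate}[i)]
\item The general fiber $X_b$ is irreducible of positive dimension,
$\pi^*\C(B)=\F$, and $\pi f=\pi g=\bar f\pi$ for a finite morphism
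$\bar f$ of $B$.
\item There are a weight $\nu$ on $\hat X$ and a dense Zariski open set
$B^\circ\subset B$ such that, for $b\in B^\circ$, both $f$ and $g$ are
orbifold coverings $X_b\to X_{\bar f(b)}$ for the restrictions of
$\nu$.
\item The periodic points of $\bar f$ whose orbit lies in $B^\circ$ are
Zariski dense. If $b$ is one of them and has period $n$, then the pair
$f^n,g^n$ is toral on $X_b$.
\end{enumerate}
If $\F=\C$, then $B$ is a point and $\hat X=X$.
\end{theorem}

Nothing special can be expected of $\bar f$. Multiplication by $2+i$
and by $2-i$ on $\C/\Z[i]$ induces, modulo $\pm1$, two commuting
Latt\`es maps of degree $5$ with no common iterate. Their homogeneous
lifts $F_1,F_2:\C^2\to\C^2$ commute up to a scalar, which we remove by
rescaling $F_1$. Let $k\geq3$ and let $P$ be any homogeneous map of
$\C^{k-1}$ of degree $5$ with $P^{-1}(0)=\{0\}$. Then $F_1\times P$ and
$F_2\times P$ define commuting endomorphisms of $\PP^k$ with no common
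iterate. Both project onto the endomorphism of $\PP^{k-2}$ defined
by $P$.

\section{Divisors invariant along the wall}\label{wall}

In this section and the next, $f$ and $g$ are commuting finite
surjective endomorphisms of a normal projective variety $X$, and
\begin{equation}\label{H}
f^*M\equiv g^*M\equiv qM\quad\text{for an ample $M$ and some }q\geq2.
\end{equation}
For a real Weil divisor $W$ put $\deg W=W\cdot M^{\dim X-1}$. The
projection formula gives
\begin{equation}\label{deg}
\deg f_a^*W=q^{\chi(a)}\deg W.
\end{equation}

\begin{lemma}\label{total}
Let $O$ be a finite set of prime divisors with
$f^{-1}O\cup g^{-1}O\subset O$. Then $f^{-1}O=g^{-1}O=O$, and there is
$n\geq1$ such that $f^{n*}D=g^{n*}D=q^nD$ for all $D\in O$.
\end{lemma}

\begin{proof}
The map $f$ sends the subset $f^{-1}O$ of $O$ onto $O$. Hence
$f^{-1}O=O$ and $f$ permutes $O$. The same holds for $g$. Take $n$
divisible by the orders of both permutations and use \eqref{deg}.
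\end{proof}

Call $W$ \emph{balanced} if $f^{n*}W=g^{n*}W$ for some $n\geq1$.
Balanced divisors form a real vector space, stable under $f^*$ and
$g^*$. The next proposition is a relative form of the theorems on
invariant hypersurfaces in \cite{ca,bmt}. The argument with logarithmic
forms goes back to Jouanolou \cite{jo}.

\begin{proposition}\label{finite}
The set $\cE$ of horizontal prime divisors that occur in some balanced
divisor is finite.
\end{proposition}

\begin{proof}
Fix a projective resolution $\tilde X\to X$ that is an isomorphism over
$X_{\rm reg}$. The balanced divisors $W$ whose strict transform
$\tilde W$ has zero class in $H^2(\tilde X,\R)$ form a subspace of
finite codimension, so it is enough to consider these.

For such a $W$, the $\partial\bar\partial$-lemma gives a function $u_W$
with $dd^cu_W=[\tilde W]$. Then $\eta_W=\partial u_W$ is a rational
$1$-form whose poles are the components of $\tilde W$. If
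$f^{n*}W=g^{n*}W$, the function $u_W\circ f^n-u_W\circ g^n$ is
pluriharmonic outside a subset of codimension two of the normal compact
space $X$. It is therefore constant, and $f^{n*}\eta_W=g^{n*}\eta_W$.

Choose among the forms $\eta_W$ a basis $\eta_1,\dots,\eta_l$ of their
span over $\C(X)$. Write any other one as $\eta_W=\sum u_j\eta_j$. For
a suitable $n$ we get
$$
\sum_j(u_j\circ f^n-u_j\circ g^n)\,f^{n*}\eta_j=0 .
$$
The forms $f^{n*}\eta_j$ are independent over $\C(X)$, so $u_j\in\F$.
In particular $u_j$ has no horizontal pole. Thus every horizontal pole
of $\eta_W$ is a pole of one of $\eta_1,\dots,\eta_l$.
\end{proof}

Let $\cD$ be the set of horizontal prime divisors outside $\cE$.
Lemma~\ref{total} applies to $\cE$, so $\cD$ is invariant under images
and preimages by $f$ and $g$. The same lemma shows that every
$D\in\cD$ has an infinite backward orbit, since otherwise $D$ would be
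balanced.

We make $\cD$ into a directed graph. Each $E\in\cD$ gives an arrow from
$fE$ to $gE$, whose \emph{gain} is $\log e_g(E)-\log e_f(E)$. Paths are
always directed and finite. The gain of a path is the sum of the gains
of its arrows.

\begin{lemma}\label{escape}
Let $D\in\cD$. If the gains of the paths starting at $D$ are bounded,
then these paths reach infinitely many vertices. If the gains of the
paths ending at $D$ are bounded, then they start at infinitely many
vertices.
\end{lemma}

\begin{proof}
The two statements are exchanged by exchanging $f$ and $g$. Suppose the
first one fails. Then from $D$ one can reach a finite, strongly
connected set $O$ that no arrow leaves. A cycle in $O$ can be repeated,
so its gain is zero. Hence there is $\kappa:O\to\R$ such that
$$
e_f(E)\,e^{-\kappa(fE)}=e_g(E)\,e^{-\kappa(gE)}
\qquad\text{whenever }fE\in O.
$$
For $W=\sum_{D'\in O}e^{-\kappa(D')}D'$ this says that
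$g^*W-f^*W$ is effective. Its degree is zero by \eqref{deg}. So $W$ is
balanced, which contradicts $O\subset\cD$.
\end{proof}

A \emph{history} is a family $(D_a)_{a\in\Z^2}$ in $\cD$ with
$f_bD_a=D_{a+b}$ for all $b\in\N^2$. Any $D\in\cD$ can be placed at any
position of some history, by choosing successive preimages under $fg$.
A history has a \emph{potential} $\varphi:\Z^2\to\R$, defined up to a
constant by
$$
\varphi(a+b)-\varphi(a)=\log e_b(D_a).
$$
The potential is nondecreasing in each coordinate. Its increments along
edges of $\Z^2$ are bounded by a constant that depends only on $f$ and
$g$. The divisors $D_a,D_{a+c},\dots,D_{a+tc}$ are the vertices of a
path of gain $\varphi(a+tc)-\varphi(a)$.

We call the pair $f,g$ \emph{tidy} if, conversely, every path has the
same vertices and the same gains as a path obtained in this way. The
word and the construction below come from the first step of Willis's
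tidying procedure \cite{wi}.

\begin{proposition}\label{tidy}
There is a finite surjective morphism $\vartheta:X\to X'$ onto a normal
projective variety such that $f,g$ descend to a tidy pair on $X'$
satisfying \eqref{H}. A prime divisor $D$ is horizontal if and only if
$\vartheta D$ is.
\end{proposition}

\begin{proof}
Write $K=\C(X)$, $\sigma=f^*$ and $\tau=g^*$. Let $K_t\subset K$ be the
compositum of the fields $\sigma^{t-i}\tau^iK$, $0\leq i\leq t$, and
put $d_t=[K_t:\sigma K_{t-1}]$. The field $K_{t+1}$ is the compositum
of $\sigma K_t$ and $\tau K_t$, and both contain $\sigma\tau K_{t-1}$.
Hence
$$
d_{t+1}\leq[\tau K_t:\tau\sigma K_{t-1}]=d_t .
$$
Choose $N$ such that $d_t$ is constant for $t>N$. Let $X'$ be the
normalization of the image of
$(f^N,f^{N-1}g,\dots,g^N):X\to X^{N+1}$. The maps $f$ and $g$ act on
$X'$, and \eqref{H} holds for the sum of the pullbacks of $M$. The
function field of $X'$ is $K_N$. The field $\F\cap K_N$ contains
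$\sigma^N\F$, so $\F$ is finite over it. This proves the last claim.

Replace $X$ by $X'$. Then $d_t=d_1$ for all $t\geq1$. The field $K_t$
is the compositum of $\sigma K_{t-1}$ and $\tau^{t-1}K_1$, and the
equality $d_t=d_1$ says that these two fields are linearly disjoint
over $\sigma\tau^{t-1}K$.

Let $E_1,\dots,E_t$ be the arrows of a path, so that $gE_i=fE_{i+1}$.
The endpoints and the gain of an arrow $E$ depend only on the valuation
ring that $E$ induces on $K_1$. It is therefore enough to find a prime
divisor $E$ such that $f^{t-i}g^{i-1}E$ and $E_i$ induce the same
valuation ring on $K_1$ for all $i$. Any history with $D_{(-t,0)}=E$
then realizes the path.

For $t=1$ take $E=E_1$. Suppose $E'$ works for $E_1,\dots,E_{t-1}$.
Carry the valuation ring of $E'$ on $K_{t-1}$ to $\sigma K_{t-1}$ by
$\sigma$, and that of $E_t$ on $K_1$ to $\tau^{t-1}K_1$ by
$\tau^{t-1}$. The two rings agree on $\sigma\tau^{t-1}K$, because
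$g^{t-1}E'=gE_{t-1}=fE_t$. By linear disjointness they have a common
extension to $K_t$, and hence to $K$. This extension lies above a prime
divisor for the finite map $fg^{t-1}$. So it is the ring of a prime
divisor $E$, and $E$ has the required property.
\end{proof}

\section{Rigidity for ramification at periodic divisors}\label{ram}

\begin{theorem}\label{weight}
Assume \eqref{H}. There is a weight $\nu$ on $X$ such that
$$
\nu(fD)=e_f(D)\,\nu(D)\qquad\text{and}\qquad\nu(gD)=e_g(D)\,\nu(D)
$$
for every horizontal prime divisor $D$.
\end{theorem}

In the three lemmas below the pair is assumed to be tidy, and
``critical'' means critical for $f$ or for $g$. Let $\ell\subset\R^2$
be a line through the origin. Say that $D\in\cD$ is \emph{trapped along
$\ell$} if there are a finite set $O$ and a constant $C$ such that
$$
D_a\in O\quad\text{and}\quad|\varphi(a)-\varphi(0)|\leq C
$$
for every history with $D_0=D$ and every $a\in\Z^2$ at distance at most
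$1$ from $\ell$.

\begin{lemma}\label{trap}
No $D\in\cD$ is trapped along any line.
\end{lemma}

\begin{proof}
Suppose $D$ is trapped along $\ell$. Take $a$ at distance at most $1$
from $\ell$ and write $a=a^+-a^-$ with $a^\pm\in\N^2$. Each component
$E$ of $f_{a^-}^*D$ sits at position $-a^-$ in some history with
$D_0=D$. Thus $f_{a^+}E\in O$ and $e_{a^-}(E)\leq e^Ce_{a^+}(E)$, that
is,
$$
f_{a^-}^*D\ \leq\ e^Cf_{a^+}^*\sum_{D'\in O}D'.
$$
By \eqref{deg}, $\chi(a)$ is bounded below for all such $a$. So $\ell$
is the wall. By tidiness, the paths starting at $D$ stay in $O$ and
have bounded gain. This contradicts lemma~\ref{escape}.
\end{proof}

The next argument is a relative of the higher rank trick of Katok and
Spatzier \cite{ks}.

\begin{lemma}\label{pcf}
Every critical $D\in\cD$ has a finite forward orbit under $\N^2$.
\end{lemma}

\begin{proof}
The set $S=\{a-b:a,b\in\N^2,\ f_aD=f_bD\}$ is a subgroup of $\Z^2$. If
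it has rank two, then some $f_bD$ has a finite forward orbit. So does
$D$, since $f_b$ is finite-to-one on divisors.

Suppose instead that $S$ lies in a line $\ell$, and consider the
histories with $D_0=D$. The positions at which a given divisor can
occur in them lie in a single coset of $S$. So there is $R$,
independent of the history, such that $D_a$ is critical only if $a$ is
within distance $R$ of $\ell$. The potential is then constant on each
side of this strip, with values $\varphi_-$ and $\varphi_+$.

Choose a coordinate direction not parallel to $\ell$. On each lattice
line in that direction, $\varphi$ goes monotonically from one of the
two values to the other in a bounded number of steps. In particular its
oscillation is bounded, uniformly in the history. If
$\varphi_-=\varphi_+$, then $\varphi$ is constant, which is impossible
because $D_0$ is critical. Hence each of these lattice lines contains a
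critical position inside the strip. For $a$ within distance $1$ of
$\ell$, the divisor $D_a$ is therefore an image or a preimage, of
bounded order, of a critical divisor. So $D$ is trapped along $\ell$,
contrary to lemma~\ref{trap}.
\end{proof}

Let $\cP$ be the union of the forward orbits of the critical divisors
in $\cD$, including these divisors. It is a finite set. For a history
put $P=\{a:D_a\in\cP\}$. Then $P+\N^2\subset P$. So any two points
outside $P$ are joined, through a common lower bound, by a lattice path
outside $P$. No critical position lies on that path, and hence
\begin{equation}\label{const}
\varphi\text{ is constant on }\Z^2\setminus P .
\end{equation}

\begin{lemma}\label{bounded}
The oscillation of the potential is bounded uniformly over all
histories.
\end{lemma}

\begin{proof}
By \eqref{const} and the bound on increments, it is enough to show that
$e_b(D)$ is bounded for $D\in\cP$ and $b\in\N^2$.

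Fix $D\in\cP$. Its forward orbit contains a divisor $D^\flat$ fixed by
$f^n$ and $g^n$ for some $n\geq1$. The function
$b\mapsto\log e_b(D^\flat)$ is additive on $n\N^2$. Let $\rho$ be its
linear extension to $\R^2$, so $\rho\geq0$ on $\N^2$. If the forward
orbit of a divisor $D'$ meets that of $D$, the multiplicativity of the
indices gives
\begin{equation}\label{rho}
\log e_b(D')=\rho(b)+O(1),\qquad b\in\N^2,
\end{equation}
with a constant depending on $D'$. We have to show that $\rho=0$.

Choose $D^*\notin\cP$ in the backward orbit of $D$. Consider any
history with $D_0=D^*$, and normalize $\varphi(0)=0$. Then $\varphi=0$
outside $P$ and $\varphi\geq0$ everywhere. The constants below do not
depend on the history. For $a\in P$, take $b\in\N^2$ with
$a+b\in\N^2$. Applying \eqref{rho} to $D^*$ and to $D_a\in\cP$, we get
$$
\varphi(a)=\log e_{a+b}(D^*)-\log e_b(D_a)=\rho(a)+O(1).
$$
For $a\notin P$, let $a'$ be the first point of $P$ on the ray
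$a+\N(1,1)$. Then $\varphi(a')=O(1)$, and so
$\rho(a)\leq\rho(a')\leq C$.

Suppose $\rho\neq0$. Fix $b\in\N^2$ with $\rho(b)$ large. If $a$ is
within distance $1$ of $\ker\rho$, the last inequality shows that
$a+b\in P$. Hence $D_a$ belongs to the finite set $f_b^{-1}\cP$, and
$0\leq\varphi(a)\leq\varphi(a+b)=O(1)$. Thus $D^*$ is trapped along
$\ker\rho$, contrary to lemma~\ref{trap}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{weight}]
We first find a solution $\nu$ with values in $(0,\infty]$ that equals
$1$ outside a finite set. Assume to begin with that the pair is tidy.
Put $\nu=\infty$ on $\cE$ and $\nu=1$ on the divisors that are not
horizontal.

By tidiness and lemma~\ref{bounded}, the gains of all paths are
bounded. Let $D\in\cD$. By lemma~\ref{escape} there is a path from a
vertex outside $\cP$ to $D$, say of gain $\omega_-$, and a path from
$D$ to a vertex outside $\cP$, say of gain $\omega_+$. Their
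concatenation is realized by a history, so $\omega_-+\omega_+=0$ by
\eqref{const}. The two paths were chosen independently. Therefore
$\omega_+$ depends only on $D$, and we set $\nu(D)=e^{-\omega_+}$. The
trivial path shows that $\nu(D)=1$ for $D\notin\cP$.

Now take a path from $D$ to a vertex outside
$\cP\cup f^{-1}\cP\cup g^{-1}\cP$. Realize it as $D_0,\dots,D_{tc}$ in
a history, and normalize $\varphi=0$ outside $P$. For each of
$b=(0,0),(1,0),(0,1)$, the path $D_b,\dots,D_{b+tc}$ ends outside
$\cP$. So $\log\nu(f_bD)=\varphi(b)$, and both equations follow.

In general, let $\nu'$ be such a solution on the variety $X'$ of
proposition~\ref{tidy}. For horizontal $D$ put
$\nu(D)=\nu'(\vartheta D)/e_\vartheta(D)$. Since $\vartheta$ is
equivariant and the indices are multiplicative, $\nu$ satisfies both
equations. It equals $1$ outside a finite set.

It remains to see that the finite values of $\nu$ are integers. Let $D$
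be horizontal with $\nu(D)<\infty$. If the backward orbit of $D$ were
finite, lemma~\ref{total} would give $\nu(D)=q^n\nu(D)$. So $D=f_aE$
for some $E$ with $\nu(E)=1$, and $\nu(D)=e_a(E)$.
\end{proof}

\section{Linearization at a periodic point}\label{lin}

\begin{theorem}\label{unif}
Let $V$ be a normal projective variety of dimension $r\geq1$. Let $f,g$
be commuting endomorphisms of $V$ such that $h=fg$ satisfies
$h^*L\cong L^q$, with $L$ ample and $q\geq2$. If $h$ is an orbifold
covering of $(V,\nu)$ for some weight $\nu$, then the pair $f,g$ is
toral.
\end{theorem}

Moraga, Y\'a\~nez and Yeong \cite{myy} obtain a closely related
description of log Calabi--Yau pairs with a polarized endomorphism,
under hypotheses on the singularities. We need arbitrary normal
varieties and two maps, so we give a direct proof. It uses the
Poincar\'e map, as in \cite{er,ds}, and a normal family of local
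symmetries, an idea due to Levin \cite{le} in dimension one.

\begin{lemma}\label{per}
Let $h$ be an endomorphism of a normal projective variety $V$ of
dimension $r\geq1$, with $h^*L\equiv qL$ for an ample $L$ and some
$q\geq2$. Let $Z\supset V_{\rm sing}$ be a proper Zariski closed set.
Then $h$ has a repelling periodic orbit disjoint from $Z$.
\end{lemma}

\begin{proof}
On a resolution, $h$ is a rational map with dynamical degrees
$1,q,\dots,q^r$, so its topological degree is strictly the largest. By
\cite{dnt}, its repelling points of period $n$, each with mass
$q^{-rn}$, converge to a probability measure that gives no mass to
proper subvarieties. Hence $h^n$ has $(1+o(1))q^{rn}$ repelling fixed
points in $V\setminus Z$.

No curve is fixed pointwise by $h^n$, so all its fixed points are
isolated. The graph of $h^n|Z$ has degree $O(q^{(r-1)n})$. By
B\'ezout's inequality, $h^n$ has $O(q^{(r-1)n})$ fixed points in $Z$.
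So only $O(nq^{(r-1)n})$ points of period $n$ have an orbit that
meets $Z$.
\end{proof}

We now work under the hypotheses of theorem~\ref{unif}. Put
$V^*=V_{\rm reg}\setminus\operatorname{supp}\Delta_\nu$. Each $h^n$ is
unramified over $V^*$ in codimension one, and hence \'etale over $V^*$
by purity of the branch locus.

Take a repelling point $p\in V^*$ with $h^n(p)=p$. The maps $f$ and $g$
preserve the finite set of fixed points of $h^n$, and they permute it
because $f^ng^n$ is the identity there. After passing to common
iterates we may assume that both fix $p$.

Let $q^{w_1},\dots,q^{w_r}$ be the moduli of the eigenvalues of $D_ph$,
so that $w_j>0$. Grade the polynomials on $\C^r$ by giving $z_j$ the
degree $w_j$, and put $\delta_t(z)=(t^{w_j}z_j)_j$. Let $\cG$ be the
group of polynomial automorphisms that preserve the filtration by
degree. It is a linear algebraic group, acting faithfully on the
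polynomials of degree at most $\max w_j$. We have
$\cG=\cU\rtimes\cG_0$, where $\cG_0$ preserves the grading and the
unipotent group $\cU$ acts trivially on the associated graded space.

By the Poincar\'e--Dulac theorem there is a chart $\Phi$ at $p$ in
which $h$ becomes an element $\Lambda\in\cG_0$. On homogeneous
polynomials of degree $w$, the eigenvalues of $\Lambda^*$ have modulus
$q^w$. The germs of $f$ and $g$ are invertible and commute with
$\Lambda$. So they preserve the grading, and are given by elements
$\Lambda_f,\Lambda_g\in\cG_0$. The formula $\Phi=h^n\Phi\Lambda^{-n}$
extends $\Phi$ to an open holomorphic map $\C^r\to V$ with discrete
fibers, and
$$
\Phi\Lambda=h\Phi,\qquad\Phi\Lambda_f=f\Phi,\qquad\Phi\Lambda_g=g\Phi .
$$

After a linear change of coordinates that respects the grading, choose
a small ball $\Omega$ about $0$ with
$\Lambda^{-1}\bar\Omega\subset\Omega$, such that $\Phi$ embeds
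$\bar\Omega$ in $V^*$. Put $\Omega_n=\Lambda^n\Omega$ for $n\in\Z$. The
powers of $\delta_q^{-1}\Lambda$ grow at most polynomially. Hence, for
$\epsilon>0$ and large $n$,
\begin{equation}\label{balls}
\delta_{q^{(1-\epsilon)n}}\Omega\subset\Omega_n
\subset\delta_{q^{(1+\epsilon)n}}\Omega .
\end{equation}

We may assume that $L$ is very ample. Let $T$ be the Green current of
$h$, the limit of the normalized pullbacks of the Fubini--Study form.
It satisfies $h^*T=qT$. On the punctured affine cone over $V$ there is
a continuous function $G=\log\|\cdot\|+O(1)$ such that
$\psi^*T=dd^c(G\circ\hat\psi)$ for every holomorphic map $\psi$ to $V$
and every lift $\hat\psi$ of $\psi$. Put $\tilde T=\Phi^*T$.

\begin{lemma}\label{normal}
The holomorphic maps $\psi$ from a fixed ball to $V$ such that
$\psi^*T$ has a potential bounded by a fixed constant form a locally
equicontinuous family. If $\psi:\C\to V$ is not constant, then
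$\psi^*T\neq0$.
\end{lemma}

\begin{proof}
Let $u$ be a potential of $\psi^*T$. Then $G\circ\hat\psi-u$ is
pluriharmonic. Multiplying $\hat\psi$ by a nowhere vanishing
holomorphic function, we can arrange that $G\circ\hat\psi=u$. If $u$ is
bounded, $\|\hat\psi\|$ is then bounded above and away from zero. Now
apply Cauchy's estimates, or Liouville's theorem with $u=0$.
\end{proof}

In particular there is $m\geq1$ with the following property:
\begin{equation}\label{m}
\begin{gathered}
\text{if $\psi:\Omega\to V$ satisfies $\psi^*T=\tilde T$ and
$\psi(\Omega_{-m})$ meets $\Phi(\Omega_{-m})$,}\\
\text{then $\psi(\Omega_{-m})\subset\Phi(\Omega)$.}
\end{gathered}
\end{equation}
Let $\cS$ be the group of holomorphic automorphisms of $\C^r$ that
preserve $\tilde T$. It is normalized by $\Lambda$, since
$\Lambda^*\tilde T=q\tilde T$.

\begin{lemma}\label{sym}
The group $\cS$ is a closed subgroup of $\cG$ and acts properly on
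$\C^r$. Moreover $\cS=N\rtimes H$, where $H=\cS\cap\cG_0$ is compact
and $N=\cS\cap\cU$ is connected and acts freely.
\end{lemma}

\begin{proof}
Let $\gamma\in\cS$, and suppose that $\gamma\Omega_n$ meets $\Omega_n$.
Apply \eqref{m} to $\psi=\Phi\gamma'$, where
$\gamma'=\Lambda^{-n-m}\gamma\Lambda^{n+m}$. On the connected set
$\Omega_{-m}$, the maps $\gamma'$ and $(\Phi|\Omega)^{-1}\psi$ agree on
an open subset, hence everywhere. So
$\gamma\Omega_n\subset\Omega_{n+m}$.

For a given $\gamma$ this holds for all large $n$. By \eqref{balls} and
Cauchy's estimates, $\gamma$ preserves the filtration, so
$\cS\subset\cG$. The subgroup $\cS$ is closed because $\tilde T$ has
continuous potentials. The inclusion
$\gamma\Omega_n\subset\Omega_{n+m}$, applied to $\gamma^{\pm1}$, gives
properness. As $H$ fixes $0$, it is compact.

Write $\gamma=\xi\kappa$ with $\xi\in\cU$ and $\kappa\in\cG_0$. Let
$\gamma_j=\Lambda^{-j}\gamma\Lambda^j$, and define $\xi_j$ and
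$\kappa_j$ in the same way. Then $\xi_j\to1$ as $j\to+\infty$. Also
$\gamma_j(0)\to0$, so $\gamma_j$ is bounded by properness. Thus
$\kappa_j$ is bounded. It is the orbit of $\kappa$ under a linear map
whose eigenvalues have modulus one, and such a bounded orbit is
recurrent. So $\kappa$ is a limit point of $\gamma_j$, and
$\kappa\in\cS$.

Finally, the powers of conjugation by $\Lambda^{-1}$ bring every
element of the Lie group $N$ close to the identity, so $N$ is
connected. A unipotent group has no nontrivial compact subgroup, so $N$
acts freely.
\end{proof}

Let $\Pi$ be the group of automorphisms $\gamma$ of $\C^r$ with
$\Phi\gamma=\Phi$. It is a discrete subgroup of $\cS$. Conjugation by
$\Lambda_f$ or by $\Lambda_g$ maps it into itself.

\begin{lemma}\label{galois}
The map $\Phi$ induces an open embedding $\C^r/\Pi\to V$ whose image
contains $V^*$.
\end{lemma}

\begin{proof}
Let $\Phi(z)=\Phi(z')\in V^*$. Then $\Phi$ is a local biholomorphism at
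$z$ and at $z'$. Let $\gamma$ be the germ with $\gamma(z)=z'$ and
$\Phi\gamma=\Phi$. Take $n$ so large that $z,z'\in\Omega_{n-m}$. The
germ $\psi=\Phi\Lambda^{-n}\gamma\Lambda^n$ at $\Lambda^{-n}z$
satisfies $h^n\psi=h^n\Phi$. So it is a local section of the normalized
fiber product of $h^n\Phi:\Omega\to V$ and $h^n:V\to V$, which is a
finite cover of $\Omega$.

Above a prime divisor $D$ of $V$, the first map has ramification index
$\nu(D)$, because $\Phi(\Omega)\subset V^*$. The indices of the second
map above $D$ divide $\nu(D)$. Hence the cover is unramified in
codimension one. By purity it is trivial, and $\psi$ extends to
$\Omega$. We have $\psi^*T=\tilde T$, so \eqref{m} extends $\gamma$ to
a map $\Omega_{n-m}\to\Omega_n$. As $n$ is arbitrary, $\gamma$ is
entire. The same is true of its inverse, so $\gamma\in\Pi$.

The map $\C^r/\Pi\to V$ is thus open and generically injective. It is
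therefore injective, and an open embedding because $V$ is normal.

Let $x\in V^*$, and take a ball about $x$ in $V^*$. All inverse
branches $\psi$ of all the $h^n$ are defined on this ball, and they
satisfy $\psi^*T=q^{-n}T$. By lemma~\ref{normal} there is a
neighborhood $U$ of $x$ such that $\psi(U)\subset\Phi(\Omega)$ whenever
$\psi(U)$ meets $\Phi(\Omega_{-1})$. If $U$ meets the image of $\Phi$,
such a branch exists, and then $U$ is contained in that image. Since
$V^*$ is connected, it is contained in the image of $\Phi$.
\end{proof}

The real Lie algebra $\fn$ of $N$ consists of polynomial vector fields
and is invariant under $\operatorname{Ad}\Lambda$. So
$\fn=\bigoplus_{w>0}\fn_w$, where the fields in $\fn_w$ lower degrees
by exactly $w$, and the eigenvalues of $\operatorname{Ad}\Lambda$ on
$\fn_w$ have modulus $q^w$. Let $E_w\subset\C^r$ be the coordinate
subspace of degree $w$. Since $N$ acts freely, evaluation at $0$ embeds
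$\fn_w$ in $E_w$.

\begin{lemma}\label{exp}
The group $\Pi$ is a lattice in $\cS$. We have
$\C^r=E_{1/2}\oplus E_1$. Evaluation at $0$ identifies $\fn_{1/2}$ with
$E_{1/2}$, and $\fn_1$ with a real form of $E_1$.
\end{lemma}

\begin{proof}
The measure $\mu=\tilde T^r$ is $\cS$-invariant and gives no mass to
proper analytic sets. By lemma~\ref{galois}, a fundamental domain
$\mathcal F$ of $\Pi$ in $\C^r$ has mass $\int_VT^r$, which is finite
and positive. Take a continuous function $\theta\geq0$ with compact
support and $\int\theta\,d\mu=1$. The group $\cS$ is unimodular. The
function $\Theta(z)=\int_\cS\theta(\gamma^{-1}z)\,d\gamma$ is
invariant, and it is bounded by properness. Fubini's theorem gives
$\operatorname{vol}(\Pi\backslash\cS)=\int_{\mathcal F}\Theta\,d\mu<\infty$.
So $\Pi$ is a lattice.

We compute the index of $\Lambda\Pi\Lambda^{-1}$ in $\Pi$ in two ways.
It equals $\mu(\Lambda\mathcal F)/\mu(\mathcal F)=q^r$. It also equals
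the ratio of the covolumes in $\cS$, which is
$|\det\operatorname{Ad}\Lambda|_{\fn}|$. Hence
\begin{equation}\label{count}
\sum_ww\dim_\R\fn_w=r=\sum_w\dim_\C E_w .
\end{equation}

Let $0\neq v\in\fn_w$, and consider the complex orbit
$\beta(\zeta)=\exp(\zeta v)0$. It satisfies
$\beta(t^w\zeta)=\delta_t\beta(\zeta)$ for $t>0$. By \eqref{balls}, for
any $\epsilon>0$ and large $R$, the curve $\beta$ maps the disc of
radius $2R$ into some $\Omega_n$ with $q^n\leq CR^{1/w+\epsilon}$. On
$\Omega_n$ the current $\tilde T$ has a potential bounded by $Cq^n$. So
the measure $\beta^*\tilde T$ has mass $O(R^{1/w+\epsilon})$ on the
disc of radius $R$. This measure is nonzero by lemma~\ref{normal}, and
it is invariant under real translations. Therefore $w\leq1$.

Suppose now that $w>1/2$. Then $[\fn_w,\fn_w]\subset\fn_{2w}=0$. If
some $v'\in\fn_w$ had $v'(0)=iv(0)$, the field $v'-iv$ would commute
with $v$ and vanish at $0$. It would then vanish along $\beta$, and
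$\beta^*\tilde T$ would be invariant under all translations. Its mass
would grow like $R^2$, which contradicts $w>1/2$. So $\fn_w$ is totally
real in $E_w$.

We have shown that $\dim_\R\fn_w$ is at most $2\dim_\C E_w$ for
$w\leq1/2$, at most $\dim_\C E_w$ for $1/2<w\leq1$, and zero for $w>1$.
In every case $w\dim_\R\fn_w\leq\dim_\C E_w$. By \eqref{count} equality
holds for all $w$, and this gives the lemma.
\end{proof}

\begin{proof}[Proof of theorem~\ref{unif}]
An element of $H$ that centralizes $N$ fixes the orbit $N\cdot0$
pointwise. By lemma~\ref{exp} its derivative at $0$ is the identity,
and since $H$ is compact the element is trivial. So $H$ is a compact
group of automorphisms of the simply connected nilpotent group $N$. A
lattice in $N\rtimes H$ is cocompact \cite{mo}. By Auslander's theorem
\cite{au}, it meets $N$ in a subgroup of finite index that is a lattice
in $N$. Put $\Pi_0=\Pi\cap N=\Pi\cap\cU$.

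The automorphism $\operatorname{Ad}\Lambda$ is rational for the
rational structure that $\Pi_0$ defines on $\fn$. Its eigenvalues have
modulus $q^{1/2}$ or $q$. If $\lambda$ is an eigenvalue of modulus $q$,
then $q^2/\lambda=\bar\lambda$ is an eigenvalue too. So $q^2/\lambda'$
is an eigenvalue for every Galois conjugate $\lambda'$ of $\lambda$,
and this forces $|\lambda'|=q$. Hence $\fn_1$ is a rational subspace.
It follows that $\Pi_0$ meets $\exp\fn_1$ in a lattice and projects to
a lattice in $N/\exp\fn_1$.

Use coordinates $(x,y)\in E_{1/2}\oplus E_1$ and put $s=\dim E_1$. The
elements of $\cU$ have the form
$$
(x,y)\mapsto(x+x_0,\ y+l(x)+y_0),\qquad l\text{ linear}.
$$
The group $\exp\fn_1$ consists of the translations in $y$ by a real
form of $E_1$, and $x_0$ identifies $N/\exp\fn_1$ with $E_{1/2}$. Thus
$Y=\C^r/\Pi_0$ is a principal bundle, with group
$\C^s/\Z^s\cong(\C^*)^s$, over a compact quotient $A$ of $E_{1/2}$.

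Every element of $\cG$ is affine in $x$ and normalizes the translations
in $y$. Conjugation by $\Lambda_f$, by $\Lambda_g$ or by an element of
$\Pi$ maps $\Pi_0$ into itself. So all of them induce bundle maps of
$Y$. Lemma~\ref{galois}, with $F=\Pi/\Pi_0$, completes the proof.
\end{proof}

\section{Assembling the proof}\label{end}

\begin{proof}[Proof of theorem~\ref{main}]
As a subfield of $K=\C(X)$, the field $\F$ is finitely generated. After
passing to iterates, which does not change $\F$, we may assume that
$\sigma=f^*$ and $\tau=g^*$ agree on $\F$.

Let $\F'$ be the algebraic closure of $\F$ in $K$, and take
$N\geq[\F':\F]$. The $N+1$ embeddings $\sigma^i\tau^{N-i}:\F'\to K$
agree on $\F$, so two of them are equal. Cancelling the common
injective factor gives $\sigma^j=\tau^j$ on $\F'$ for some $j\geq1$.
Hence $\F'=\F$. The rational fibration defined by $\F$ therefore has
irreducible general fibers, say of dimension $r$. If $r=0$, then $\F=K$
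and $f=g$. Assume from now on that $r\geq1$.

We make the fibration regular by the Chow reduction, as in \cite{na}.
Take $L$ very ample. Let $B$ be the normalization of the closure of the
family of general fibers in the Chow variety of $X$. Let $\hat X$ be
the normalization of the closure of the graph of the fibration in
$X\times B$, and let $\bar f$ be the rational map of $B$ induced by
both $f$ and $g$. Write $Z_b$ for the cycle of $X$ corresponding to
$b\in B$.

General fibers have the same degree, so $f_*Z_b=q^rZ_{\bar f(b)}$ for
general $b$. By continuity, $f_*Z_b=q^rZ_{b'}$ for all $(b,b')$ in the
closure of the graph of $\bar f$. Since $f$ is finite, each of $b$ and
$b'$ determines the other up to finitely many choices. By Zariski's
main theorem $\bar f$ is a finite morphism. Hence $f$ and $g$ lift to
finite morphisms of $\hat X$, and i) holds.

Let $L_B$ be the ample bundle on $B$ given by the Chow embedding. For a
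curve $C\subset B$ we have $L_B\cdot C=L^{r+1}\cdot Z_C$, where $Z_C$
is the cycle swept out by the $Z_b$, $b\in C$. The projection formula
gives
$$
q^{r+1}L_B\cdot C=L^{r+1}\cdot f_*Z_C=q^r\,\bar f^*L_B\cdot C .
$$
So $\bar f^*L_B\equiv qL_B$, and \eqref{H} holds on $\hat X$ for the
sum of the pullbacks of $L$ and $L_B$.

The horizontal divisors of $\hat X$ are those that dominate $B$. Let
$\nu$ be the weight given by theorem~\ref{weight}. The ramification
divisor of $f$ differs from $f^*\Delta_\nu-\Delta_\nu$ by a divisor
that does not dominate $B$, and the same is true for $g$. For $b$ in a
dense Zariski open set $B^\circ$ the following hold:
\begin{itemize}
\item $\bar f$ is a local biholomorphism of manifolds at $b$;
\item the fibers over $b$ and $\bar f(b)$ are normal and irreducible,
and $\pi$ is smooth along them outside a subset of codimension two;
\item these fibers avoid the finitely many divisors above that do not
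dominate $B$, and they cut the support of $\Delta_\nu$ in reduced
divisors.
\end{itemize}
The ramification divisors of $f$ and $g$ then restrict to those of the
maps $X_b\to X_{\bar f(b)}$. This proves ii).

If $\dim B>0$, lemma~\ref{per} applied to $\bar f$ shows that the
periodic orbits contained in $B^\circ$ are Zariski dense. Let $b$ lie
on such an orbit, of period $n$. The map $X_b\to X$ is finite, so $L$
pulls back to an ample bundle that polarizes $f^n$ and $g^n$ on $X_b$.
By ii), their product is an orbifold covering of $X_b$.
Theorem~\ref{unif} gives iii).
\end{proof}

\begin{proof}[Proof of theorem~\ref{proj}]
Apply theorem~\ref{main} to $f^i$ and $g^j$. There is no rank one
factor, so $\F=\C$. Thus these maps have no common iterate, and $B$ is
a point. By iii) the pair is toral. By ii), some iterate of each of $f$
and $g$ is an orbifold covering of $(\PP^k,\nu)$. Such a map sends its
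critical divisors into the support of $\Delta_\nu$, and it sends that
support into itself. So the critical divisors of $f$ and $g$ have
finite forward orbits.
\end{proof}

\end{document}
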